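\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\Cov}{Cov}

\title{Decomposition Methods with Optimal Communication:\\ Accelerated Rates Are Optimal Among All Protocols}
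\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many bits two agents must exchange to minimize $f(x)+g(y)$ subject to $n$ linear constraints $Ax+By=c$, when $f$ and $g$ are convex, one agent knows $(f,A)$, and the other knows $(g,B)$. Accelerated augmented Lagrangian methods solve this problem at the rate $\Oc(1/k)$, or $\Oc(1/k^2)$ under strong convexity. These rates are known to be optimal for methods that reach the data through an oracle. We prove that they are optimal among all randomized communication protocols, with unlimited local computation, once $n$ exceeds a fixed power of $1/\eps$. First, the communication complexity of an $\eps$-solution is $\Theta(n/\eps)$ bits, and $\Theta(n/\sqrt\eps)$ bits under strong convexity, however many rounds are allowed. Second, $\Omega(1/\eps)$ rounds, respectively $\Omega(1/\sqrt\eps)$ rounds, remain necessary even with $n^2\eps^{\Oc(1)}$ bits. Third, least squares with condition number $\kappa$ requires $\Omega(n\sqrt\kappa\log(1/\eps))$ bits in high dimension, and the conjugate gradient method makes an optimal number of passes among low-memory streaming algorithms. The lower bounds follow from a conservation law for the posterior score of a planted solution, which holds for every protocol that sends far fewer than $n^2$ bits.
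\end{abstract}

\section{Introduction}\label{sec:intro}
This paper concerns the cost of solving the convex problem
\begin{equation}\label{eq:P}
F^\star:=\min_{z=(x,y)}\big\{F(z):=f(x)+g(y)\ \ \text{s.t.}\ \ Ax+By=c\big\}
\end{equation}
by decomposition. Here $f$ and $g$ are proper, closed, and convex, $A\in\R^{n\times p_1}$, $B\in\R^{n\times p_2}$, and $c\in\R^n$. Agent~1 holds $(f,A)$ and must produce $x$. Agent~2 holds $(g,B)$ and must produce $y$. Both know $c$. We ask how much they have to communicate.

\paragraph{Literature review}
Tran-Dinh and Zhu \cite{TZ} gave augmented Lagrangian-based decomposition methods for \eqref{eq:P} whose last iterate converges at the rate $\Oc(1/k)$, and at the rate $\Oc(1/k^2)$ under strong convexity; see also \cite{CP,LL}. In each iteration the agents exchange a few vectors in $\R^n$. The last iterate of the classical alternating direction method of multipliers is slower in the worst case \cite{CSYZZ}.

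The optimality of these rates is argued in \cite{TZ} from the lower bounds of Woodworth and Srebro \cite{WS} for proximal oracles. Lower bounds for matrix-vector oracles have since been proved in many settings \cite{BHSW,DEM,KB,OX,SER,XD}. An agent, however, is not confined to an oracle. It knows its own function completely, and it may send a sketch, a preconditioner, or any other encoding of it. Arjevani and Shamir \cite{AS} proved lower bounds on the number of communication rounds, under a structural assumption on how the agents generate their points. Their bound without this assumption concerns a single round. The lower bounds for compressed communication in \cite{HHCYY} also restrict the algorithm, and they let an adversary choose the compressor.

The study of unrestricted protocols goes back to Tsitsiklis and Luo \cite{TL}, whose lower bound is of order $n\log(1/\eps)$ bits. Korhonen and Alistarh \cite{KA} extended it to many agents and showed that it is tight for quadratics of constant condition number. Bounds of order $n^2$ are known for linear systems and regression at high precision \cite{GLPSWY,VWW}, and for one-pass algorithms \cite{DKS}. To our knowledge, no lower bound for unrestricted protocols matched an accelerated rate. In particular, it was not known whether a well-chosen encoding could beat the $n/\eps$ numbers sent by the methods of \cite{TZ} by a power of $1/\eps$.

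\paragraph{Our approach}
We plant a Gaussian point near two random affine subspaces, one for each agent. We then follow the \emph{score} of the point, that is, the gradient of its log-density given the transcript. An integration by parts along each subspace yields a conservation law, which forces the score to stay almost parallel to both subspaces. We show that the score cannot jump, and that it must become long if the protocol succeeds. Its increments therefore provide many almost orthogonal vectors close to a random subspace. Each such vector costs $\Omega(n)$ bits.

Several ingredients have antecedents. Fisher information and the van Trees inequality are used for communication bounds in \cite{BHO}. Planted models give query lower bounds in \cite{SER}, and lower bounds for general first-order methods in \cite{CMW}. We control posterior covariances by averaging over a noise level, as in \cite{EM,Eldan}.

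\paragraph{Our contribution}
Let $K$ be the iteration count of the methods in \cite{TZ}. It is of order $1/\eps$ for convex objectives and $1/\sqrt\eps$ for strongly convex ones.
\begin{itemize}
\item[(a)] If $n$ is at least a fixed power of $K$, every randomized protocol for \eqref{eq:P} sends $\Omega(nK)$ bits.
\item[(b)] In the same range, every protocol that sends at most $n^2/K^{20}$ bits uses $\Omega(K)$ rounds.
\item[(c)] A quantized parallel augmented Lagrangian method uses $\Oc(nK)$ bits and $\Oc(K)$ rounds. Thus (a) and (b) are tight up to absolute constants.
\item[(d)] For least squares with condition number $\kappa$, we prove the analogues of (a) and (b) with $\sqrt\kappa\log(1/\eps)$ in place of $K$, and we deduce a tight bound on the number of passes of streaming algorithms.
\end{itemize}
Some condition on the dimension is unavoidable, because an agent can describe an affine subspace with about $n^2$ numbers. The power of $K$ that we require is large, and we have not optimized it. We do not know whether (a) holds as soon as $n\geq K$.

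\paragraph{Paper organization}
Section~\ref{sec:model} defines the problem class and the protocols. Section~\ref{sec:lower} states the lower bounds, and Section~\ref{sec:upper} gives the matching algorithm. Section~\ref{sec:ext} treats least squares and streaming. Section~\ref{sec:conn} relates the conservation law to operator splitting. The appendices contain the proofs.

\section{Problem class and communication model}\label{sec:model}
\subsection{Basic notation}
We write $\norm{\cdot}$ for the Euclidean norm and the operator norm, and $\norm{\cdot}_F$ for the Frobenius norm. The orthogonal projector onto a subspace $U$ is $P_U$. For a vector field $\Phi$, the Jacobian is $\nabla\Phi$, and $\dv\Phi=\tr\nabla\Phi$. We set $\prox_f(x):=\arg\min_w\{f(w)+\frac12\norm{w-x}^2\}$. All constants hidden in $\Oc$, $\Omega$, and $\Theta$ are absolute.

\subsection{Fundamental assumption and approximate solutions}
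Fix $R,D>0$ and $0\leq\mu\leq D/R$. Both agents know these numbers.

\begin{assumption}\label{as}
The functions $f$ and $g$ are proper, closed, and $\mu$-strongly convex (merely convex if $\mu=0$), and $\norm A,\norm B\leq1$. The Lagrangian $F(z)-\ip{\lambda,Ax+By-c}$ has a saddle point with $\norm{x^\star},\norm{y^\star}\leq R$ and $\norm{\lambda^\star}\leq D$.
\end{assumption}

We use the accuracy criterion of \cite{TZ}, with the feasibility residual scaled by $D$.

\begin{definition}
A point $z=(x,y)$ is an \emph{$\eps$-solution} if $|F(z)-F^\star|\leq\eps$ and $D\norm{Ax+By-c}\leq\eps$.
\end{definition}

The parallel methods of \cite{TZ} find an $\eps$-solution in $\Oc(K)$ iterations, where
\begin{equation}\label{eq:K}
K:=\min\Big\{\frac{RD}{\eps},\ \frac{D}{\sqrt{\mu\eps}}\Big\}.
\end{equation}
The second term is $+\infty$ when $\mu=0$. We always assume $K\geq1$.

\subsection{Protocols}
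In a \emph{protocol}, the agents share a source of random numbers and send bits one at a time. The string of bits sent is the \emph{transcript}. The random numbers and the bits sent so far determine whether the protocol stops and, if not, who speaks next. Each bit, and each agent's output, is an arbitrary measurable function of that agent's data, the random numbers, and the bits sent so far. A \emph{round} is a maximal run of bits from one agent. Bits and rounds are counted in the worst case. On inputs outside the intended class, the protocol is cut off when either budget is exhausted. A protocol \emph{solves} a class of problems if it succeeds on each member with probability at least $2/3$.

\section{Lower bounds for all protocols}\label{sec:lower}
\subsection{The main theorem}
Appendix~\ref{app:red} proves the following result.

\begin{theorem}\label{th:main}
There are absolute constants $K_0,c_0>0$ with the following property. Let $K\geq K_0$ and $n\geq K^{70}$. Consider a protocol that finds an $\eps$-solution of every instance of \eqref{eq:P} satisfying Assumption~\ref{as}, with probability at least $2/3$.
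\begin{itemize}
\item[\rm(a)] It sends at least $c_0nK$ bits.
\item[\rm(b)] If it sends at most $n^2/K^{20}$ bits, then it uses at least $c_0K$ rounds.
\end{itemize}
This remains true if the protocol only has to handle $A=I$, $B=-I$, and $c=0$.
\end{theorem}

We comment on the statement.
\begin{itemize}
\item Part (a) allows any number of rounds. So compressing the messages and taking more iterations cannot reduce the total below order $nK$.
\item Part (b) allows messages far longer than a vector. It removes from the optimality claims of \cite{TZ} every assumption on the form of the algorithm.
\item In the hard instances, $f$ and $g$ are each a multiple of the distance to an affine subspace plus a multiple of $\norm{\cdot}^2$.
\end{itemize}

\subsection{The underlying estimation problem}\label{sec:est}
Let $\omega_0\leq1/400$ be a small absolute constant. Choose parameters with
\begin{equation}\label{eq:par}
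0<\omega\leq\omega_0,\qquad 0<\delta\leq\omega/32,\qquad n\geq\delta^{-70},\qquad \rho:=\tfrac{1-\omega}{2},\qquad T:=\delta^4,
\end{equation}
such that $\rho n$ is an integer. Let $U$ and $V$ be uniformly distributed subspaces of $\R^n$ of dimension $\rho n$. Let $X_0$ be a standard Gaussian vector and $W$ a standard Brownian motion in $\R^n$. These four objects are independent. Set $X_u:=X_0+W_u$. The agents receive the affine subspaces
\begin{equation}\label{eq:Z}
Z_1:=X_0+U\qquad\text{and}\qquad Z_2:=X_T+V,
\end{equation}
respectively, but not the points $X_0$ and $X_T$. Both subspaces pass close to $X_0$, and the smallest angle between them is of order $\omega$. Locating $X_0$ is the hard task, as Appendix~\ref{app:est} shows.

\begin{theorem}\label{th:est}
There is an absolute constant $c_1\in(0,1]$ with the following property. Suppose that a deterministic protocol sends at most $C$ bits on the inputs \eqref{eq:Z}, and that some function $\hat x$ of its transcript satisfies $\Pb(\norm{\hat x-X_0}\leq\delta\sqrt n)\geq1/2$. Then:
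\begin{itemize}
\item[\rm(a)] $C\geq c_1n\,\omega^{-1}\log(1/\delta)$.
\item[\rm(b)] If $C\leq\delta^{18}n^2$, the protocol uses at least $c_1\omega^{-1}\log(1/\delta)$ rounds.
\end{itemize}
\end{theorem}

\section{A parallel decomposition algorithm with optimal communication}\label{sec:upper}
Rounding the messages of an existing method would lose a logarithmic factor. We avoid this loss by sending second differences in the linearized augmented Lagrangian method, which is a case of the primal-dual method of \cite{CP}. Quantization with memory serves the same purpose for gradient methods in \cite{LKH}.

\begin{algo}[Quantized parallel augmented Lagrangian method]\label{alg}
Given $z^0=(x^0,y^0)$, $R_0>0$, and $N\geq1$, set $\eta:=D/R_0$ and $h:=R_0/\sqrt{nN}$. For $k=0,\dots,N-1$:
\begin{enumerate}
\item Agent~1 rounds $A(x^k+\sum_{j=1}^kx^j)$ to a nearest point $w_1^k$ of $h\mathbb Z^n$. Agent~2 rounds $B(y^k+\sum_{j=1}^ky^j)$ to $w_2^k$ in the same way.
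\item Agent~$i$ sends the integer vector $(w_i^k-2w_i^{k-1}+w_i^{k-2})/h$ in the code of Lemma~\ref{le:code}, where $w_i^{-1}=w_i^{-2}=0$.
\item Both agents compute $\hat\lambda^k:=-\eta\big(w_1^k+w_2^k-(k+1)c\big)$ and update in parallel
\[
x^{k+1}:=\prox_{f/(6\eta)}\big(x^k+\tfrac1{6\eta}A^\top\hat\lambda^k\big),\qquad
y^{k+1}:=\prox_{g/(6\eta)}\big(y^k+\tfrac1{6\eta}B^\top\hat\lambda^k\big).
\]
\end{enumerate}
The output is $\bar z:=\frac1N\sum_{k=1}^Nz^k$.
\end{algo}

\paragraph{Per-iteration complexity}
Each agent evaluates one proximal operator and multiplies once by its matrix and once by the transpose. The output is an average, unlike that of \cite{TZ}. The lower bounds hold for every kind of output. Appendix~\ref{app:up} contains the analysis.

\begin{theorem}\label{th:up}
Under Assumption~\ref{as} and for every $n$, Algorithm~\ref{alg}, restarted if $\mu R^2>\eps$, finds an $\eps$-solution with $\Oc(nK)$ bits and $\Oc(K)$ rounds. Hence, for $K\geq K_0$ and $n\geq K^{70}$, the deterministic and the randomized communication complexities of \eqref{eq:P} are both
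\[
\Theta\Big(n\min\Big\{\frac{RD}{\eps},\ \frac{D}{\sqrt{\mu\eps}}\Big\}\Big).
\]
\end{theorem}

\section{Extensions}\label{sec:ext}
\subsection{Least squares}
Let $M\in\R^{2n\times n}$ and $b\in\R^{2n}$ satisfy $\norm M\leq2$ and $\norm b\leq1$, and let $M^\top M$ have condition number at most $\kappa$. Agent~1 holds the first $n$ rows of $[M\ b]$, and agent~2 holds the others. Agent~1 must output $x$ with
\begin{equation}\label{eq:ls}
\norm{Mx-b}\leq\min_w\norm{Mw-b}+\eps .
\end{equation}
The conjugate gradient method does this in $\Oc(\sqrt\kappa\log(1/\eps))$ iterations. The next theorem is also proved in Appendix~\ref{app:red}.

\begin{theorem}\label{th:ls}
Let $\kappa$ exceed a large absolute constant, $\eps\leq1/25$, and $n\geq(\kappa/\eps)^{70}$. Every protocol that solves \eqref{eq:ls} sends $\Omega(n\sqrt\kappa\log(1/\eps))$ bits. If it sends at most $n^2(\eps/\kappa)^{20}$ bits, then it uses $\Omega(\sqrt\kappa\log(1/\eps))$ rounds.
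\end{theorem}

\subsection{Streaming algorithms}
A streaming algorithm makes $p$ passes over the rows of $[M\ b]$, keeps $S$ bits of memory between rows, and computes its output from its final memory. It may be randomized, and it may process a row in any way.

\begin{corollary}
Under the conditions of Theorem~\ref{th:ls}, every streaming algorithm for \eqref{eq:ls} with $S\leq n^2(\eps/\kappa)^{22}$ makes $\Omega(\sqrt\kappa\log(1/\eps))$ passes.
\end{corollary}
\begin{proof}
We may assume $p\leq\kappa/\eps$. The agents simulate the algorithm by handing over its memory. This takes $2p$ rounds and $2pS\leq n^2(\eps/\kappa)^{20}$ bits.
\end{proof}

\section{Connection to Peaceman--Rachford splitting}\label{sec:conn}
Given the transcript, the density of $X_u$ is a product of two factors, one from each agent. Its score is accordingly a sum $s=\alpha+\beta$. Let $\gamma$ be the score before any communication. Proposition~\ref{pr:cons} states that, up to a small error,
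\begin{equation}\label{eq:cons0}
\norm{s-\rho^{-1}P_U(\beta+\gamma)}^2+\norm{s-\rho^{-1}P_V\alpha}^2=\rho^{-1}\Big(\frac n{1+u}+\omega\norm s^2\Big).
\end{equation}
For $\omega=0$, the two vectors on the left are the residuals of the equations
\[
\alpha=\gamma+(2P_U-I)(\beta+\gamma),\qquad \beta=(2P_V-I)\alpha .
\]
These are fixed-point equations of Peaceman--Rachford type. The same structure underlies vector approximate message passing \cite{RSF}. When one iterates two reflections, the norm of the residual never changes. Identity \eqref{eq:cons0} says that no other use of far fewer than $n^2$ bits can change it either.

\appendix
\section{Auxiliary lemmas}
The three lemmas below are standard.

\begin{lemma}\label{le:stein}
Let $p$ be a smooth positive probability density on $\R^n$ with $\nabla^2\log p\succeq-\Lambda I$, where $\Lambda>0$. For every smooth vector field $\Phi$,
\[
\int\big(\dv\Phi+\ip{\Phi,\nabla\log p}\big)^2p\leq\int\big(\norm{\nabla\Phi}_F^2+\Lambda\norm\Phi^2\big)p .
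\]
\end{lemma}
\begin{proof}
If $\Phi$ has compact support, two integrations by parts turn the left side into
$\int\big(\tr[(\nabla\Phi)^2]-\ip{\Phi,(\nabla^2\log p)\Phi}\big)p$. In general, we may assume that the right side is finite. Multiply $\Phi$ by cutoff functions that equal one on growing balls and whose gradients tend uniformly to zero, and apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{le:sub}
Let $U$ and $V$ be as in Section~\ref{sec:est}.
\begin{itemize}
\item[\rm(a)] For $C\geq1$ and any fixed family of at most $2^C$ nonzero $n\times n$ matrices $H$,
\[
\E\max_H\frac{\big(\tr(P_UH)-\rho\tr H\big)^2}{\norm H_F^2}=\Oc(C/n).
\]
\item[\rm(b)] With probability at least $1-3e^{-\omega^2n/800}$,
\begin{equation}\label{eq:sharp}
\norm{P_{U^\perp}w}^2+\norm{P_{V^\perp}w}^2\geq(\omega/5)^2\norm w^2\qquad\text{for all }w\in\R^n.
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
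(a) Write $P_U=QP_0Q^\top$ with $Q$ uniform in $SO(n)$. If $\norm H_F=1$, then $Q\mapsto\tr(QP_0Q^\top H)$ has mean $\rho\tr H$ and is $2$-Lipschitz for the Frobenius norm. An $L$-Lipschitz function on $SO(n)$ deviates from its mean by at least $t$ with probability at most $2e^{-(n-2)t^2/(24L^2)}$ \cite[Theorem 5.17]{Meckes}. Take a union bound and integrate in $t$.

(b) Realize $U$ and $V$ as the kernels of independent standard Gaussian matrices $G_1,G_2$ with $(1+\omega)n/2$ rows each. Stack them into $G$. For an $m\times n$ standard Gaussian matrix, each of the events $\sigma_{\max}>\sqrt m+\sqrt n+t$ and (when $m\geq n$) $\sigma_{\min}<\sqrt m-\sqrt n-t$ has probability at most $e^{-t^2/2}$ \cite[Theorem II.13]{DS}. With $t=\omega\sqrt n/20$ we obtain $\norm{G_i}\leq2\sqrt n$ and $\sigma_{\min}(G)\geq\frac25\omega\sqrt n$. Finally, $\norm{Gw}^2=\norm{G_1P_{U^\perp}w}^2+\norm{G_2P_{V^\perp}w}^2$.
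\end{proof}

\begin{lemma}\label{le:code}
There is a prefix-free code for $\mathbb Z^n$ in which $m$ has length $\Oc\big(n\log(2+\norm m/\sqrt n)\big)$.
\end{lemma}
\begin{proof}
Give each coordinate a prefix-free codeword of length $\Oc(\log(2+|m_i|))$, and use the concavity of the logarithm.
\end{proof}

\section{Analysis of the estimation problem}\label{app:est}
\subsection{The scores of a transcript}
Fix a deterministic protocol that sends at most $C\geq1$ bits. A \emph{partial transcript} $\Pi$ is the transcript stopped by a rule that looks only at the bits sent so far. It takes at most $2^C$ values $\pi$, and we ignore those of probability zero. By induction on the length of $\pi$,
\begin{equation}\label{eq:rect}
\{\Pi=\pi\}=\{Z_1\in\mathcal A_\pi\}\cap\{Z_2\in\mathcal B_\pi\}
\end{equation}
for some sets $\mathcal A_\pi$ and $\mathcal B_\pi$. A bit from agent~1 shrinks $\mathcal A_\pi$ and leaves $\mathcal B_\pi$ unchanged, and symmetrically for agent~2.

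Let $\varphi_u$ be the density of $N(0,uI)$. For $0<u<T$, define the smooth positive functions
\[
a_u^\pi(x):=\E\big[\mathbf 1\{Z_1\in\mathcal A_\pi\}\,\varphi_u(x-X_0)\big],\qquad
b_u^\pi(x):=\int\Pb(w+V\in\mathcal B_\pi)\,\varphi_{T-u}(w-x)\,dw .
\]
Given $X_u$, the past $(U,(X_t)_{t\leq u})$ and the future $(V,(X_t)_{t\geq u})$ are independent. By \eqref{eq:rect}, they are also independent given $(X_u,\Pi)$, and the joint density of $(X_u,\Pi)$ is $a_u^\pi(x)b_u^\pi(x)$. Define the vector fields
\[
\alpha_u:=\nabla\log a_u^\pi,\qquad\beta_u:=\nabla\log b_u^\pi,\qquad s_u:=\alpha_u+\beta_u,\qquad\gamma_u(x):=-\frac{x}{1+u}.
\]
When a field or one of its derivatives appears as a random variable, it is evaluated at $(x,\pi)=(X_u,\Pi)$. Put $\xi_u:=-W_u/u$ and $\zeta_u:=(W_T-W_u)/(T-u)$. Differentiating under the integral sign gives
\begin{equation}\label{eq:tw}
\begin{aligned}
\alpha_u&=\E[\xi_u\mid X_u,\Pi],&\qquad\nabla\alpha_u&=\Cov(\xi_u\mid X_u,\Pi)-I/u,\\
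\beta_u&=\E[\zeta_u\mid X_u,\Pi],&\nabla\beta_u&=\Cov(\zeta_u\mid X_u,\Pi)-I/(T-u).
\end{aligned}
\end{equation}

From now on, $u$ and $v$ are independent and uniform on $\mathcal I:=[T/3,2T/3]$, and independent of everything else. Every conditioning includes them, unless we explicitly average over one of them. An omitted time index means $u$. Set
\[
\vartheta:=T^{-1}\big(n^{-1/4}+\sqrt C/n\big).
\]
For real random variables, we write
\[
Y\preccurlyeq Y'\quad\text{if}\quad\E(Y-Y')_+=\Oc(\vartheta n),\qquad\qquad
Y\approx Y'\quad\text{if}\quad\E|Y-Y'|=\Oc(\vartheta n).
\]
We call $(Y-Y')_+$, respectively $|Y-Y'|$, the \emph{error} of the relation. These relations may be added and chained a bounded number of times. They may be multiplied by bounded nonnegative variables. By Jensen's inequality, they may also be averaged over $v$. A smooth field $\Phi_u^\pi(x)$ is \emph{admissible} if
\[
\E\norm\Phi^2=\Oc(n/T)\qquad\text{and}\qquad\E\norm{\nabla\Phi}_F^2=\Oc(n/T^2).
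\]

\begin{lemma}\label{le:basic}
For every partial transcript:
\begin{itemize}
\item[\rm(a)] The fields $\alpha,\beta,\gamma,s$ are admissible.
\item[\rm(b)] $-\dv\alpha\approx\norm\alpha^2$ and $-\dv\beta\approx\norm\beta^2$.
\item[\rm(c)] On the event $u<v$, we have $\norm{\beta_u}^2\preccurlyeq\norm{\beta_v}^2$ and $\norm{\alpha_v}^2\preccurlyeq\norm{\alpha_u}^2$.
\item[\rm(d)] Let $Q:=\frac3T\int_{\mathcal I}\norm{\beta_t}^2dt$ and $L:=\log b^\Pi_{2T/3}(X_{2T/3})-\log b^\Pi_{T/3}(X_{T/3})$. Then $Q\approx6L/T$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The claim is clear for $\gamma$. By \eqref{eq:tw}, $\E\norm{\alpha_t}^2$ and $\E\norm{\beta_t}^2$ are at most $3n/T$ for $t\in\mathcal I$.

Let $\mathcal F_t$ be generated by $\Pi$ and the path of $X$ up to time $t$. By the conditional independence of past and future, $\beta_t=\E[\zeta_t\mid\mathcal F_t]$. For $t<t'$ in $\mathcal I$, the centered Gaussian vector $\zeta_{t'}-\zeta_t$ has covariance at most $(3/T)I$ and is uncorrelated with $W_T-W_t$. It is therefore independent of $U$, $V$, $X_T$, and the path up to time $t$, taken together. In particular, it is independent of $\mathcal F_t$. Hence $\beta_t=\E[\zeta_{t'}\mid\mathcal F_t]$, and $(\beta_t)_{t\in\mathcal I}$ is a square-integrable martingale.

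Conditioning on $\Pi=\pi$ is an absolutely continuous change of measure, so $X$ remains a continuous semimartingale with quadratic variation $tI$. It\^o's formula then gives
\[
\E\int_{\mathcal I}\norm{\nabla\beta_t}_F^2\,dt=\E\norm{\beta_{2T/3}}^2-\E\norm{\beta_{T/3}}^2\leq 3n/T .
\]
Thus $\E\norm{\nabla\beta}_F^2\leq9n/T^2$. The same argument applies to $\alpha$ in reversed time. Indeed, for $t<t'$, the vector $\xi_t-\xi_{t'}$ is independent of $U$, $V$, $X_0$, and the path after time $t'$, and the reversal of $X$ is a diffusion with unit diffusion matrix.

(b) By \eqref{eq:tw}, $\dv\alpha+\norm\alpha^2=\E[\norm{\xi_u}^2-n/u\mid X_u,\Pi]$. Its $L^2$ norm is at most $3\sqrt{2n}/T$. The same holds for $\beta$.

(c) For $u<v$, we have $\ip{\beta_u,\beta_v-\beta_u}=\E[\ip{\beta_u,\zeta_v-\beta_u}\mid\mathcal F_v]$. Split $\zeta_v-\beta_u$ into $\zeta_v-\zeta_u$ and $\zeta_u-\beta_u$. By the independence in (a), the first part contributes $\Oc(\sqrt n/T)$ in $L^1$. By \eqref{eq:tw} and the Cauchy--Schwarz inequality, the second contributes at most
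\[
\E\Big[\norm{\beta_u}\big(\norm{\nabla\beta_u}_F+3/T\big)^{1/2}\Big]=\Oc(n^{3/4}/T).
\]
Now use $\norm{\beta_v}^2-\norm{\beta_u}^2\geq2\ip{\beta_u,\beta_v-\beta_u}$. Reversing time gives the claim for $\alpha$.

(d) Given $\Pi=\pi$, the process $X$ is the Doob transform of Brownian motion by $b_t^\pi$. So $dX_t=\beta_t\,dt+d\widetilde W_t$ on $\mathcal I$, for an $(\mathcal F_t)$-Brownian motion $\widetilde W$. Since $b_t^\pi$ solves the backward heat equation, It\^o's formula gives
\[
L=\frac12\int_{\mathcal I}\norm{\beta_t}^2dt+\int_{\mathcal I}\ip{\beta_t,d\widetilde W_t}.
\]
The first term is $TQ/6$, and the second has $L^2$ norm at most $\sqrt n$.
\end{proof}

\subsection{The conservation law}
The bound on the number of bits enters through the next lemma.

\begin{lemma}\label{le:ibp}
Every admissible field $\Phi$ satisfies
\[
\ip{\Phi,s}\approx-\dv\Phi,\qquad
\ip{\Phi,P_U(\beta+\gamma)}\approx\rho\ip{\Phi,s},\qquad
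\ip{\Phi,P_V\alpha}\approx\rho\ip{\Phi,s}.
\]
\end{lemma}
\begin{proof}
Knowing $Z_1$ amounts to knowing $U$ and $m_1:=P_{U^\perp}X_0$. Knowing $Z_2$ amounts to knowing $V$ and $m_2:=P_{V^\perp}X_T$. The conditional densities of $X_u$ given $\Pi$, given $(\Pi,Z_1)$, and given $(\Pi,Z_2)$ are proportional, respectively, to
\[
a_u^\Pi(x)\,b_u^\Pi(x),\qquad
e^{-\frac{\norm{P_Ux}^2}{2(1+u)}-\frac{\norm{P_{U^\perp}x-m_1}^2}{2u}}\,b_u^\Pi(x),\qquad
a_u^\Pi(x)\,e^{-\frac{\norm{P_{V^\perp}x-m_2}^2}{2(T-u)}}.
\]
By \eqref{eq:tw}, each satisfies the hypothesis of Lemma~\ref{le:stein} with $\Lambda=6/T$. The first has score $s$. The score of the second has projection $P_U(\beta+\gamma)$ on $U$, and the score of the third has projection $P_V\alpha$ on $V$.

Apply Lemma~\ref{le:stein} to these densities with the fields $\Phi$, $P_U\Phi$, and $P_V\Phi$, and average over the conditioning. We find that each of
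\[
\dv\Phi+\ip{\Phi,s},\qquad
\tr(P_U\nabla\Phi)+\ip{\Phi,P_U(\beta+\gamma)},\qquad
\tr(P_V\nabla\Phi)+\ip{\Phi,P_V\alpha}
\]
has $L^2$ norm $\Oc(\sqrt n/T)$.

The subspace $U$ is independent of $(u,X_u)$. Given $(u,X_u)$, the matrix $\nabla\Phi$ is one of at most $2^C$ fixed matrices. Lemma~\ref{le:sub}(a) and the Cauchy--Schwarz inequality yield
\[
\E\big|\tr(P_U\nabla\Phi)-\rho\dv\Phi\big|=\Oc\big(\sqrt{C/n}\big)\cdot\Oc\big(\sqrt n/T\big)=\Oc(\vartheta n).
\]
The same bound holds for $V$, and the three relations follow.
\end{proof}

\begin{proposition}\label{pr:cons}
For every partial transcript,
\begin{equation}\label{eq:cons}
\norm{s-\rho^{-1}P_U(\beta+\gamma)}^2+\norm{s-\rho^{-1}P_V\alpha}^2\approx\rho^{-1}\Big(\frac n{1+u}+\omega\norm s^2\Big).
\end{equation}
Moreover,
\begin{gather}
\norm{P_{U^\perp}s}^2\preccurlyeq3\big(n+\omega\norm s^2\big),\label{eq:near}\\
\norm s^2\approx\norm\alpha^2+\norm\beta^2,\qquad
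\rho\norm s^2\preccurlyeq\norm\alpha^2,\qquad
\rho\norm s^2\preccurlyeq\norm\beta^2+n.\label{eq:bal}
\end{gather}
\end{proposition}
\begin{proof}
Expand the squares and apply Lemma~\ref{le:ibp} with $\Phi=s$, $\Phi=\beta+\gamma$, and $\Phi=\alpha$. This gives
\begin{equation}\label{eq:two}
\begin{aligned}
\norm{s-\rho^{-1}P_U(\beta+\gamma)}^2&\approx\rho^{-1}\ip{\beta+\gamma,s}-\norm s^2,\\
\norm{s-\rho^{-1}P_V\alpha}^2&\approx\rho^{-1}\ip{\alpha,s}-\norm s^2 .
\end{aligned}
\end{equation}
Also $\ip{\gamma,s}\approx-\dv\gamma=n/(1+u)$. Adding the two lines and using $1-2\rho=\omega$ proves \eqref{eq:cons}. The first square in \eqref{eq:cons} is at least $\norm{P_{U^\perp}s}^2$, which gives \eqref{eq:near}.

Lemmas~\ref{le:basic}(b) and \ref{le:ibp} show that $\ip{\alpha,s}\approx\norm\alpha^2$ and $\ip{\beta,s}\approx\norm\beta^2$. Their sum is the first relation in \eqref{eq:bal}. The other two follow because the left sides in \eqref{eq:two} are nonnegative.
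\end{proof}

\subsection{The score cannot jump}
A short block of the transcript may contain many rounds. We show that it still achieves no more than a bounded number of rounds could. The point is that $\norm\alpha^2$ and $\norm\beta^2$ are nearly equal and vary with $u$ in opposite directions. Hence both are nearly constant in $u$, and they can be read off from a log-likelihood ratio.

\begin{lemma}\label{le:jump}
Let the partial transcript $\Pi'$ extend $\Pi$ either by at most one round or by at most $nT$ bits. Then its score $s'$ satisfies
\[
\norm{s'}^2\preccurlyeq\norm s^2+29\big(n+\omega\norm s^2\big).
\]
\end{lemma}
\begin{proof}
Primes refer to $\Pi'$. Let $\chi:=(1-\rho)/\rho$. Since $\omega\leq1/400$, we have $1/\rho\leq2.01$, $\chi\leq1.01$, and $\chi^5\leq1+16\omega$. From \eqref{eq:bal},
\begin{equation}\label{eq:bal2}
\norm\beta^2\preccurlyeq(1-\rho)\norm s^2\preccurlyeq\chi\norm\alpha^2,\qquad
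\norm\alpha^2\preccurlyeq(1-\rho)\norm s^2+n\preccurlyeq\chi\norm\beta^2+n/\rho .
\end{equation}

\emph{One round.} On every outcome, $\beta'=\beta$ or $\alpha'=\alpha$. In either case, \eqref{eq:bal} for $\Pi'$ and \eqref{eq:bal2} for $\Pi$ give $\rho\norm{s'}^2\preccurlyeq(1-\rho)\norm s^2+n$. This implies the claim.

\emph{At most $nT$ bits.} On the event $u>v$, Lemma~\ref{le:basic}(c) and \eqref{eq:bal2} give
\[
\norm{\beta_u}^2\preccurlyeq\chi\norm{\alpha_u}^2\preccurlyeq\chi\norm{\alpha_v}^2\preccurlyeq\chi^2\norm{\beta_v}^2+3n .
\]
On the event $u<v$, the same bound follows directly from Lemma~\ref{le:basic}(c). By symmetry, it also holds with $u$ and $v$ exchanged. Averaging over $v$, we obtain
\begin{equation}\label{eq:avg}
\norm\beta^2\preccurlyeq\chi^2Q+3n\qquad\text{and}\qquad Q\preccurlyeq\chi^2\norm\beta^2+3n,
\end{equation}
and likewise for $\Pi'$.

Next we compare $L'$ with $L$. Pointwise, $a_t^{\Pi'}\leq a_t^\Pi$ and $b_t^{\Pi'}\leq b_t^\Pi$. Therefore
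\[
L'-L\leq Y:=\log\frac{a_t^\Pi(X_t)\,b_t^\Pi(X_t)}{a_t^{\Pi'}(X_t)\,b_t^{\Pi'}(X_t)}\qquad\text{with }t=T/3 .
\]
Here $e^{-Y}$ is the conditional probability of the observed value of $\Pi'$ given $(X_t,\Pi)$. There are at most $2^{nT}$ such values, so $\E e^Y\leq2^{nT}$ and $\E(Y-nT)_+\leq1$. Lemma~\ref{le:basic}(d) now gives $Q'\preccurlyeq Q+6n$. Together with \eqref{eq:avg}, this yields $\norm{\beta'}^2\preccurlyeq\chi^4\norm\beta^2+13n$. Finally, by \eqref{eq:bal} and \eqref{eq:bal2},
\[
\norm{s'}^2\preccurlyeq\rho^{-1}\big(\norm{\beta'}^2+n\big)\preccurlyeq\chi^5\norm s^2+29n .\qedhere
\]
\end{proof}

\subsection{The proof of Theorem~\ref{th:est}}
\emph{Step 1: Checkpoints.} Since $\omega^{-1}\log(1/\delta)\leq\delta^{-2}$, we may assume $C\leq n\delta^{-2}$ in part (a). In part (b) we may assume that there are at most $\delta^{-2}$ rounds. We choose partial transcripts $\Pi_0,\dots,\Pi_m$, where $\Pi_0$ is empty and $\Pi_m$ is the whole transcript.
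\begin{itemize}
\item For (a), $\Pi_j$ consists of the first $j\lfloor nT\rfloor$ bits. Then $m=\Oc(\delta^{-6})$ and $\vartheta=\Oc(\delta^{-4}n^{-1/4})=\Oc(\delta^{13})$.
\item For (b), $\Pi_j$ consists of the first $j$ rounds, and $m$ is the worst-case number of rounds. Then $m\leq\delta^{-2}$ and $\vartheta=\Oc(\delta^5)$.
\end{itemize}
In both cases, $(m+1)^2\vartheta=\Oc(\delta)$. In this proof, $s_j$ denotes the score of $\Pi_j$ at time $u$, and
\[
q_j:=1+\omega\norm{s_j}^2/n .
\]

\emph{Step 2: A good event.} Project $\hat x$ onto the ball of radius $2\sqrt n$. This does not increase $\norm{\hat x-X_0}$ when $\norm{X_0}\leq2\sqrt n$, and it makes the field $x\mapsto\hat x-x$ admissible for $\Pi_m$. We have the following $\Oc((m+1)^2)$ relations:
\begin{gather}
\ip{s_j,s_{j'}}\approx\norm{s_j}^2\quad(j<j'),\label{eq:r1}\\
\norm{P_{U^\perp}s_j}^2\preccurlyeq3nq_j,\label{eq:r2}\\
\norm{s_{j+1}}^2\preccurlyeq\norm{s_j}^2+29nq_j,\label{eq:r3}\\
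\norm{s_0}^2\preccurlyeq n,\qquad\ip{\hat x-X_u,s_m}\approx n.\label{eq:r4}
\end{gather}
Indeed, $s_j$ is an admissible field for $\Pi_{j'}$, so both sides of \eqref{eq:r1} are $\approx-\dv s_j$ by Lemma~\ref{le:ibp}. Relations \eqref{eq:r2} and \eqref{eq:r3} are \eqref{eq:near} and Lemma~\ref{le:jump}. Relation \eqref{eq:r4} follows from Lemma~\ref{le:ibp} and $s_0=\gamma$.

The sum of all the errors in \eqref{eq:r1}--\eqref{eq:r4} has mean $\Oc(\delta n)$. Let $\mathcal G$ be the event that this sum is at most $n/2$ and that $\norm{\hat x-X_u}\leq2\delta\sqrt n$. If $\omega_0$ is small, the first condition has probability at least $0.9$, and so does the event $\{\norm{X_0}\leq2\sqrt n,\ \norm{W_u}\leq\delta\sqrt n\}$. Hence $\Pb(\mathcal G)\geq0.3$.

On $\mathcal G$, \eqref{eq:r4} gives $\norm{s_m}\geq\sqrt n/(4\delta)$. Using also \eqref{eq:r3} and $\delta\leq\omega/32$, we get
\begin{equation}\label{eq:q}
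q_0\leq2,\qquad q_{j+1}\leq(1+30\omega)q_j,\qquad q_m\geq\frac{\omega}{16\delta^2}\geq\frac2\delta .
\end{equation}
Thus $m\geq\log(1/\delta)/(30\omega)$, which proves (b).

\emph{Step 3: Many almost orthogonal vectors close to $U$.} Let $j_0:=0$. As long as it exists, let $j_i$ be the first index after $j_{i-1}$ with $q_{j_i}\geq(1+100\omega)q_{j_{i-1}}$. Let $j_N$ be the last index so obtained, and set $\Delta_i:=s_{j_i}-s_{j_{i-1}}\neq0$ for $1\leq i\leq N$. In the rest of this step we work on $\mathcal G$.

By \eqref{eq:q}, $q_{j_i}\leq e^{130\omega}q_{j_{i-1}}\leq2q_{j_{i-1}}$ and $q_m\leq e^{130\omega(N+1)}q_0$. Hence
\[
N\geq N_0:=\frac{\log(1/\delta)}{200\,\omega}.
\]
By \eqref{eq:r1} and \eqref{eq:r2},
\begin{align*}
\norm{\Delta_i}^2&\geq\norm{s_{j_i}}^2-\norm{s_{j_{i-1}}}^2-n\geq99\,n\,q_{j_{i-1}},\\
\norm{P_{U^\perp}\Delta_i}^2&\leq6n(q_{j_i}+q_{j_{i-1}})+n\leq19\,n\,q_{j_{i-1}}.
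\end{align*}
So the unit vectors $e_i:=\Delta_i/\norm{\Delta_i}$ satisfy $\norm{P_Ue_i}^2\geq3/4$.

For $i<i'$, expand $\ip{\Delta_i,\Delta_{i'}}$ into four inner products and replace each by the right side of \eqref{eq:r1}. The main terms cancel. Each error of \eqref{eq:r1} occurs for at most four pairs $(i,i')$, so $\sum_{i<i'}|\ip{\Delta_i,\Delta_{i'}}|\leq2n$. Since $\norm{\Delta_i}^2\geq99n$, it follows that $\sum_{i\neq i'}\ip{e_i,e_{i'}}^2\leq1$.

\emph{Step 4: The cost of these vectors.} Let $H:=\sum_{i=1}^Ne_ie_i^\top$. On $\mathcal G$, we have $\tr H=N$, $\tr(P_UH)\geq3N/4$, and $\norm H_F^2\leq2N$. As $\rho<1/2$,
\[
\frac{\big(\tr(P_UH)-\rho\tr H\big)^2}{\norm H_F^2}\geq\frac{N}{32}\geq\frac{N_0}{32}\qquad\text{on }\mathcal G .
\]
The matrix $H$ is a function of $(u,X_u,\Pi_m)$, and $U$ is independent of $(u,X_u)$. Lemma~\ref{le:sub}(a), applied conditionally on $(u,X_u)$, gives $0.3\,N_0/32=\Oc(C/n)$. This proves (a).\qed

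\section{From optimization to estimation}\label{app:red}
\subsection{A restart lemma}
For the subspaces \eqref{eq:Z}, let $\Psi(x):=\big(\dist(x,Z_1)^2+\dist(x,Z_2)^2\big)^{1/2}$. This function is $\sqrt2$-Lipschitz. When \eqref{eq:sharp} holds,
\begin{equation}\label{eq:psi}
\Psi(X_0)\leq\norm{W_T}\qquad\text{and}\qquad\norm{x-X_0}\leq\frac5\omega\big(\Psi(x)+\norm{W_T}\big).
\end{equation}
Let $0<\tau\leq1/25$. Consider a protocol in which agent~$i$ holds $Z_i$, and both agents know a point $x_0$ and a number $\psi>0$. We call it a \emph{$\tau$-reducer} if, whenever
\begin{equation}\label{eq:promise}
\eqref{eq:sharp}\text{ holds},\qquad\Psi(x_0)\leq\psi,\qquad\norm{W_T}\leq\tau\psi,
\end{equation}
agent~1 obtains, with probability at least $2/3$, a point $x$ with $\Psi(x)\leq2\tau\psi$.

\begin{lemma}\label{le:restart}
Suppose that \eqref{eq:par} holds with $\delta=\tau\omega/32$ and with $\omega_0$ small enough. Then every $\tau$-reducer sends $\Omega(n\,\omega^{-1}\log(1/\tau))$ bits. If it sends at most $\delta^{20}n^2$ bits, it uses $\Omega(\omega^{-1}\log(1/\tau))$ rounds.
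\end{lemma}
\begin{proof}
We build an estimation protocol. With probability at least $0.9$, the input satisfies \eqref{eq:sharp}, $\Psi(0)\leq4\sqrt n$, and $\norm{W_T}\leq2\delta^2\sqrt n$. Fix such an input. The agents start from $(x_0,\psi)=(0,4\sqrt n)$ and repeat the following trial, with fresh random numbers, while $\psi>\omega\delta\sqrt n/10$.
\begin{enumerate}
\item They run the reducer, and agent~1 obtains $x$.
\item If $\norm{x-x_0}>10\psi/\omega$, agent~1 replaces $x$ by $x_0$. It then sends a nearest point $\tilde x$ to $x$ in $x_0+(\tau\psi/\sqrt n)\mathbb Z^n$. By Lemma~\ref{le:code}, this takes $\Oc(n\log(1/\delta))$ bits.
\item Agent~$i$ announces whether $\dist(\tilde x,Z_i)\leq3\tau\psi$. If both answers are positive, the trial succeeds and $(x_0,\psi)$ is replaced by $(\tilde x,5\tau\psi)$.
\end{enumerate}

The test preserves $\Psi(x_0)\leq\psi$. While the loop runs, $\tau\psi\geq3\delta^2\sqrt n\geq\norm{W_T}$. So \eqref{eq:promise} holds in every trial. If $\Psi(x)\leq2\tau\psi$, then \eqref{eq:psi} gives $\norm{x-x_0}\leq10\psi/\omega$, and $\Psi(\tilde x)\leq3\tau\psi$. Each trial thus succeeds with conditional probability at least $2/3$.

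Since $5\tau\leq\sqrt\tau$, the loop ends after $J\leq5\log(1/\delta)/\log(1/\tau)$ successes. At that point \eqref{eq:psi} gives $\norm{x_0-X_0}\leq\delta\sqrt n$. We stop after at most $6J$ trials. By Markov's inequality, the loop has then ended with probability at least $3/4$. The overall success probability exceeds $1/2$, and we fix the random numbers so that this remains true.

If the reducer uses $C_r$ bits and $m_r$ rounds, the new protocol uses at most $6J\big(C_r+\Oc(n\log(1/\delta))\big)$ bits and $6J(m_r+2)$ rounds. Theorem~\ref{th:est}(a) yields
\[
C_r\geq\frac{c_1}{30}\,\frac{n\log(1/\tau)}{\omega}-\Oc\big(n\log(1/\delta)\big).
\]
The last term is absorbed for small $\omega_0$, because $\log(1/\delta)\leq\log(1/\tau)\big(1+\log(32/\omega)\big)$. If $C_r\leq\delta^{20}n^2$, the new protocol sends at most $\delta^{18}n^2$ bits, and Theorem~\ref{th:est}(b) bounds $m_r$ in the same way.
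\end{proof}

\subsection{The proof of Theorem~\ref{th:main}}
By \eqref{eq:K}, $K\eps/D\leq R$ and $D^2/(K^2\eps)\geq\mu$. The protocol therefore solves the smaller class in which $R$ and $\mu$ take these values. By rescaling the variables and the objective, it solves the class
\begin{equation}\label{eq:class}
R=K\eps',\qquad D=1,\qquad\mu=1/(K^2\eps')
\end{equation}
to accuracy $\eps'$, for any $\eps'>0$, when $A=I$, $B=-I$, and $c=0$.

Take $\tau=1/25$, and take $\omega\in[1500/K,1501/K]$ such that $\rho n$ is an integer. Then $\delta=\omega/800\geq1/K$, so \eqref{eq:par} holds for large $K_0$, and $n^2/K^{20}\leq\delta^{20}n^2$. By Lemma~\ref{le:restart}, it suffices to turn the protocol into a $\tau$-reducer of the same cost.

Assume \eqref{eq:promise}. Set $\eps':=\psi/100$, so that $\tau\psi=4\eps'$. With $\mu$ as in \eqref{eq:class}, the agents form
\[
f(x):=\tfrac12\dist(x_0+x,Z_1)+\tfrac\mu2\norm x^2,\qquad
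g(y):=\tfrac12\dist(x_0+y,Z_2)+\tfrac\mu2\norm y^2,
\]
with the constraint $x-y=0$.

We check that this instance lies in the class \eqref{eq:class}. By \eqref{eq:psi}, $\norm{X_0-x_0}\leq10\psi/\omega\leq\frac23K\eps'$. Evaluating $F$ at $x=y=X_0-x_0$ gives $F^\star\leq2\eps'+\frac49\eps'\leq\frac52\eps'$. The solution $x^\star=y^\star$ therefore satisfies $\Psi(x_0+x^\star)\leq2F^\star\leq5\eps'$, and \eqref{eq:psi} gives $\norm{x^\star}\leq\frac23K\eps'+45\eps'/\omega\leq K\eps'$. Since $f$ and $g$ are finite, a multiplier $\lambda^\star\in\partial f(x^\star)$ exists, and $\norm{\lambda^\star}\leq\frac12+\frac1K\leq1$.

Every $\eps'$-solution $(x,y)$ satisfies
\[
\Psi(x_0+x)\leq2\big(f(x)+g(y)\big)+\norm{x-y}\leq2(F^\star+\eps')+\eps'\leq8\eps'=2\tau\psi .
\]
So the protocol, with output $x_0+x$, is a $\tau$-reducer.\qed

\subsection{The proof of Theorem~\ref{th:ls}}
Take $\tau=\eps$, and take $\omega\in[8/\sqrt\kappa,9/\sqrt\kappa]$ such that $\rho n$ is an integer. Then $\delta=\eps\omega/32\geq\eps/\kappa$, so \eqref{eq:par} holds. Assume \eqref{eq:promise} and set
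\[
M:=\begin{bmatrix}P_{U^\perp}\\P_{V^\perp}\end{bmatrix},\qquad
b:=\frac1\psi\begin{bmatrix}P_{U^\perp}(X_0-x_0)\\P_{V^\perp}(X_T-x_0)\end{bmatrix}.
\]
Agent~$i$ can form its rows from $Z_i$. We have $\norm M\leq\sqrt2$, and the condition number of $M^\top M$ is at most $50/\omega^2\leq\kappa$. Moreover, $\psi\norm{Mx-b}=\Psi(x_0+\psi x)$. Hence $\norm b\leq1$ and $\min_w\norm{Mw-b}\leq\tau$. Any $x$ satisfying \eqref{eq:ls} thus has $\Psi(x_0+\psi x)\leq2\tau\psi$. We have obtained a $\tau$-reducer, and Lemma~\ref{le:restart} applies.\qed

\section{Convergence analysis of Algorithm~\ref{alg}}\label{app:up}
\begin{lemma}\label{le:up}
Suppose that $\norm{x^0-x^\star},\norm{y^0-y^\star}\leq R_0$ and $R/N\leq R_0\leq R$. Let $\eps_N:=9R_0D/N$. Then Algorithm~\ref{alg} sends $\Oc(nN)$ bits in at most $2N$ rounds. Its output is an $\eps_N$-solution and satisfies $\frac\mu2\norm{\bar z-z^\star}^2\leq\eps_N$.
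\end{lemma}
\begin{proof}
Let $r^k:=Ax^k+By^k-c$, $\lambda^k:=-\eta\sum_{j=1}^kr^j$, and $d^k:=\norm{z^k-z^{k-1}}$. By construction,
\[
\hat\lambda^k=\lambda^{k+1}+\eta(r^{k+1}-r^k+e^k),
\]
where the rounding error satisfies $\norm{e^k}\leq h\sqrt n=R_0/\sqrt N$. Also $\norm{r^{k+1}-r^k}^2\leq2(d^{k+1})^2$. For every $\lambda\in\R^n$, the optimality conditions of the proximal steps, the definition of $\lambda^k$, and Young's inequality give, respectively,
\begin{align*}
F(z^{k+1})-F^\star&\leq\ip{\hat\lambda^k,r^{k+1}}+3\eta\big(\norm{z^k-z^\star}^2-\norm{z^{k+1}-z^\star}^2-(d^{k+1})^2\big),\\
\ip{\lambda^{k+1}-\lambda,r^{k+1}}&=\tfrac1{2\eta}\big(\norm{\lambda^k-\lambda}^2-\norm{\lambda^{k+1}-\lambda}^2\big)-\tfrac\eta2\norm{r^{k+1}}^2,\\
\ip{\hat\lambda^k-\lambda^{k+1},r^{k+1}}&\leq\tfrac\eta2\norm{r^{k+1}}^2+2\eta(d^{k+1})^2+\eta R_0^2/N .
\end{align*}
Add these and sum over $k$. For $\norm\lambda\leq2D$, we obtain
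\begin{equation}\label{eq:sum}
\sum_{k=1}^N\big(F(z^k)-F^\star-\ip{\lambda,r^k}\big)+\eta\sum_{k=1}^N(d^k)^2\leq7\eta R_0^2+\frac{\norm\lambda^2}{2\eta}\leq9R_0D .
\end{equation}

Let $\bar r:=A\bar x+B\bar y-c$. Convexity and maximization over $\lambda$ give $F(\bar z)-F^\star+2D\norm{\bar r}\leq\eps_N$. The saddle point property gives $F(\bar z)-F^\star+D\norm{\bar r}\geq\frac\mu2\norm{\bar z-z^\star}^2\geq0$. These two inequalities prove the claims on the output.

Taking $\lambda=\lambda^\star$ in \eqref{eq:sum} gives $\sum_k(d^k)^2\leq9R_0^2$, and so $\sum_kd^k\leq3R_0\sqrt N$. For $k\geq2$, the second difference of agent~1's unrounded vector is $A\big(2(x^k-x^{k-1})-(x^{k-1}-x^{k-2})\big)$, and similarly for agent~2. Each integer vector $m^k$ that is sent therefore satisfies
\[
\norm{m^k}/\sqrt n\leq2+\sqrt N\,(2d^k+d^{k-1})/R_0 .
\]
These bounds sum to at most $11N$ per agent. By Lemma~\ref{le:code}, the messages with $k\geq2$ take $\Oc(nN)$ bits. For $k\leq1$, we have $\norm{m^k}/\sqrt n=\Oc(\sqrt N R/R_0)=\Oc(N^{3/2})$, so these messages take $\Oc(n\log(2N))$ bits.
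\end{proof}

\begin{proof}[The proof of Theorem~\ref{th:up}]
If $\mu R^2\leq\eps$, then $K=RD/\eps$. Apply Lemma~\ref{le:up} with $z^0=0$, $R_0=R$, and $N=\lceil9K\rceil$.

Otherwise $K=D/\sqrt{\mu\eps}$. For $j=0,1,\dots$, run the algorithm with radius $R_j:=2^{-j}R$ and $N_j:=\lceil72D/(\mu R_j)\rceil\geq2^j$ iterations. Start run $0$ at the origin, and start each later run at the previous output. By induction and Lemma~\ref{le:up}, run $j$ returns a $(\mu R_j^2/8)$-solution within distance $R_{j+1}$ of $z^\star$. Stop after the first run with $\mu R_j^2/8\leq\eps$. That run has $R_j\geq\sqrt{\eps/\mu}$, so $\sum_jN_j=\Oc(K)$. The last assertion of the theorem follows from Theorem~\ref{th:main}.
\end{proof}

\end{document}
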